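\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Denjoy invariant curves in smooth convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a dense set of $C^\infty$ strongly convex billiard tables has an invariant curve on which the dynamics is a Denjoy counterexample. The same holds for suitable $C^\infty$-small potential perturbations of integrable twist maps. This answers, in class $C^\infty$, Mather's question on non-minimal irrational invariant curves. The curve bounds a Birkhoff region of instability, and its Aubry--Mather set has Hausdorff dimension zero.
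\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The billiard map of a strongly convex planar table is an area-preserving twist map of an annulus. Its essential invariant curves are the barriers that orbits cannot cross. Lazutkin \cite{La} found many of them near the boundary of every sufficiently smooth table. According to the recent preprints \cite{OA}, they foliate a neighborhood of the boundary only when the table is an ellipse. For other tables one wants to know what remains of a curve once it has broken, and whether the remnant lets orbits through.

Aubry--Mather theory describes the remnant. For a rational rotation number it consists of minimizing periodic orbits and of connections between them. Baldom\'a, Florio, Leguil and M.-Seara \cite{BFLS} proved that, for a generic analytic table, the separatrices of all these periodic orbits cross transversally, so that orbits do pass. This holds only generically: separatrices may also coincide and form an invariant curve, as they do in an ellipse.

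For an irrational rotation number the remnant is a Cantor set, and the corresponding question is much older. Must orbits pass through its gaps, or can the Cantor set lie on an invariant curve? In the second case the dynamics on the curve is a Denjoy counterexample. Denjoy's theorem does not exclude this, because Birkhoff's theorem only makes the curve Lipschitz. Whether it can happen for a twist map of class $C^3$ or $C^\infty$ is a question usually attributed to Mather; see \cite{He,MF,AF}.

Herman \cite{He} constructed examples of class $C^{3-\varepsilon}$. Arnaud \cite{Ar1,Ar2} obtained non-differentiable Denjoy curves for $C^1$ and $C^2$ twist maps, and placed them on the boundary of a region of instability. Avila and Fayad \cite{AF} constructed a non-differentiable curve with minimal dynamics for a $C^1$ twist map. We know of no earlier Denjoy curve for a twist map of class $C^3$. Billiards are a more restrictive class still, since only a function of one variable can be perturbed.

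Informally, we prove the following.

\begin{theoalph}
Every $C^\infty$ strongly convex table can be approximated, in the $C^\infty$ topology, by tables whose billiard map has an invariant curve with irrational rotation number and a wandering interval. This curve bounds a Birkhoff region of instability.
\end{theoalph}

The proof uses the configuration that \cite{BFLS} removes, namely an invariant curve made of coinciding separatrices. Such a curve has wandering intervals, but its rotation number is rational. Orbits at distance $\varepsilon$ from it spend a time of order $\log(1/\varepsilon)$ near the saddle. Changing that distance by a bounded factor therefore shifts their return position by an amount of order one. Consequently, a perturbation of size $\varepsilon$ in \emph{every} $C^r$ norm can create a new invariant curve with an essentially arbitrary return map. We make the new curve consist of separatrices again, with the same wandering interval and a longer period, and we iterate.

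Several ingredients are classical. Choosing the curve first and then computing the perturbation is Herman's device \cite{He}; for billiards it is the string construction. The rescaled return map is a separatrix map \cite{PT}, and rescalings of this kind underlie the universality results of Gelfreich and Turaev \cite{GT}. Keeping an interval wandering along a sequence of approximations is in the spirit of Hall's smooth Denjoy homeomorphism \cite{Ha}. For density among billiards we start from the rational caustics of Kaloshin and Zhang \cite{KZ}.

Our perturbations use cut-off functions, and we have no control on the arithmetic type of the rotation number beyond its irrationality. We do not settle whether Denjoy curves exist for analytic tables, or with Diophantine rotation number.

The paper is organized as follows. Section~\ref{sec:main} states the results. Section~\ref{sec:proof} deduces them from two propositions. Section~\ref{sec:AM} collects facts on invariant curves, and Section~\ref{sec:close} shows how to make an almost invariant curve invariant. The two propositions are proved in Sections~\ref{sec:first}--\ref{sec:zone}.

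\section{Main results}\label{sec:main}

\subsection{Setting and topology}
Let $\T=\R/\Z$, and give $C^\infty(\T)$ its usual complete metrizable topology. We work with lifts to the plane and write $T(x,y)=(x+1,y)$. For $V\in C^\infty(\T)$, consider the generating function
\[
L_V(x,x')=L(x,x')+c(x,x')\,V(\psi),\qquad \psi=(1-\theta)x+\theta x'.
\]
It defines a map $f_V\colon(x,y)\mapsto(x',y')$ by $y=-\partial_1L_V$ and $y'=\partial_2L_V$. We treat two cases together.

\emph{Twist maps.} Here $L\in C^\infty(\R^2)$ satisfies $L(x+1,x'+1)=L(x,x')$, and $\partial_1\partial_2L$ is bounded above by a negative constant. We take $c=1$ and $\theta=0$.

\emph{Billiards.} Let $\varrho(x)$ be the support function, in the direction $e^{2\pi ix}$, of a $C^\infty$ table with positive curvature. On the strip $0<x'-x<1$ we take
\[
\theta=\tfrac12,\qquad c=-2\sin\pi(x'-x),\qquad L=c\,\varrho(\psi).
\]
Up to sign, this is the generating function of Bialy and Mironov \cite{BM}. For $V$ small, $f_V$ is the billiard map of the table with support function $\varrho+V$, acting on oriented lines.

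In both cases $\partial_1\partial_2L_V<0$, and $c$ never vanishes.

An \emph{invariant curve} is an invariant graph of a continuous $1$-periodic function of $x$. By Birkhoff's theorem all essential invariant curves are of this form. The dynamics on such a curve is an increasing homeomorphism $h$ of $\R$ commuting with $x\mapsto x+1$, which we call its \emph{circle map}. An interval $J$ is \emph{wandering} if the intervals $h^n(J)+i$, $(n,i)\in\Z^2$, are pairwise disjoint.

\subsection{Statement of main results}

\begin{theorem}\label{thm:main}
Suppose that $f_0$ has an invariant curve $\Gamma_0$ which is the graph of a $C^\infty$ function and consists of periodic points. Then there exist arbitrarily small $V\in C^\infty(\T)$ such that $f_V$ has an invariant curve $\Gamma$, arbitrarily close to $\Gamma_0$, with the following properties.
\begin{enumerate}[label=(\Alph*)]
\item Its rotation number $\omega$ is irrational, and its circle map has a wandering interval.
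\item Its minimal set, which is the Aubry--Mather set of rotation number $\omega$, is a Cantor set of Hausdorff dimension zero.
\item For some $\delta>0$, the map $f_V$ has no invariant curve with rotation number in $(\omega-\delta,\omega)$.
\end{enumerate}
\end{theorem}

Property (C) says that $\Gamma$ bounds a Birkhoff region of instability. Taking $L=\frac12(x'-x)^2$ gives the answer to Mather's question.

\begin{corollary}
There exist arbitrarily small $V\in C^\infty(\T)$ such that the map
\[
(x,y)\mapsto\bigl(x+y+V'(x),\ y+V'(x)\bigr)
\]
has an invariant curve satisfying (A)--(C).
\end{corollary}

\begin{corollary}
The tables having an invariant curve that satisfies (A)--(C) are dense among $C^\infty$ strongly convex tables.
\end{corollary}

\begin{proof}
Analytic tables are dense. Kaloshin and Zhang \cite[Theorem 1.1(1) and Section 6]{KZ} show that an analytic strongly convex boundary can be approximated, uniformly on a complex strip, by boundaries with the following property. For some $q\ge3$ there is an analytic parametrization $r\colon\T\to\R^2$ such that $r(s),r(s+1/q),r(s+2/q),\dots$ is a billiard trajectory for every $s$.

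Both ends of the chord from $r(s)$ to $r(s+1/q)$ move forward with $s$, so its direction has positive derivative. These chords therefore form a smooth graph of periodic points, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Separatrix circles}
An \emph{arc} is the graph of a $C^\infty$ function of $x$ over a compact interval. For integers $p,q$ we write $f^{[p,q]}=T^{-p}f^q$.

\begin{definition}
Let $p$ and $q\geq1$ be coprime. A \emph{separatrix circle of type $(p,q)$} is an invariant curve containing a hyperbolic periodic orbit such that:
\begin{itemize}
\item $h^q(x)=x+p$ on this orbit, and $h^q(x)>x+p$ elsewhere;
\item the pieces of the curve between consecutive points of the orbit are arcs.
\end{itemize}
These pieces are the \emph{links}. The \emph{multiplier} is the eigenvalue $\mu>1$ of $Df^{[p,q]}$ at the orbit.
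\end{definition}

A link is an unstable branch of its left endpoint and a stable branch of its right endpoint. The group generated by $f$ and $T$ permutes the links transitively, and the stabilizer of a link is generated by $f^{[p,q]}$. Hence a compact interval is wandering exactly when it lies under the interior of a link and is disjoint from its image by $h^q-p$.

\subsection{The two perturbations}
The first proposition starts the induction. It is proved in Section~\ref{sec:first}.

\begin{proposition}\label{prop:first}
Under the hypothesis of Theorem~\ref{thm:main}, there exist arbitrarily small $V$ such that $f_V$ has a separatrix circle arbitrarily close to $\Gamma_0$.
\end{proposition}

The second is the inductive step. It is proved in Sections~\ref{sec:step} and~\ref{sec:zone}.

\begin{proposition}\label{prop:step}
Let $\Gamma$ be a separatrix circle of $f_V$, of type $(p,q)$ and multiplier $\mu$, and let $J$ be a compact wandering interval. There exist $\hat V_m\to V$ in $C^\infty(\T)$ and separatrix circles $\Gamma_m$ of $f_{\hat V_m}$ converging uniformly to $\Gamma$. Their types $(p_m,q_m)$ satisfy $p_mq-pq_m=1$ and $q_m\to\infty$. Moreover, for all large $m$:
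\begin{enumerate}[label=(\roman*)]
\item $J$ is wandering for $\Gamma_m$, and the multiplier of $\Gamma_m$ exceeds $2$;
\item if $\mu>2$, then $f_{\hat V_m}$ has no invariant curve whose circle map satisfies
\begin{equation}\label{eq:between}
h^q\ge\id+p\qquad\text{and}\qquad h^{q_m}\le\id+p_m.
\end{equation}
\end{enumerate}
\end{proposition}

The last ingredient is proved in Section~\ref{sec:AM}.

\begin{lemma}\label{lem:sign}
Suppose that $f_V$ has a separatrix circle of type $(p,q)$. If $V'$ is close enough to $V$, then every invariant curve of $f_{V'}$ with rotation number $p/q$ satisfies either $h^q\ge\id+p$ everywhere or $h^q\le\id+p$ everywhere.
\end{lemma}

\subsection{End of the proof}
We construct functions $V_k$, separatrix circles $\Gamma_k$ of types $(p_k,q_k)$ with circle maps $h_k$, and compact intervals $J_k$ wandering for $h_k$. Proposition~\ref{prop:first} gives $V_1$ and $\Gamma_1$. Let $J_1$ be any compact wandering interval with non-empty interior.

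Suppose that level $k$ has been constructed. Choose a fundamental domain of $h_k^{q_k}-p_k$ containing $J_k$ in its interior. Finitely many of its iterates cover all of $\T$ except $q_k$ arbitrarily short intervals. We fix such a number of iterates, and then take a compact interval $J_{k+1}\supset J_k$ filling almost all of the interior of this fundamental domain. This gives an integer $n_k$ and finitely many open intervals $U_i$ with
\begin{equation}\label{eq:cover}
\T\setminus\bigcup_{|n|\le n_k}h_k^n(\operatorname{int}J_{k+1})\subset\bigcup_iU_i,
\qquad \sum_i|U_i|^{1/k}<\frac1k .
\end{equation}
We apply Proposition~\ref{prop:step} with $J=J_{k+1}$ to obtain level $k+1$, with $q_{k+1}\ge2q_k$.

The following three statements persist under small changes of $(V_k,\Gamma_k)$:
\begin{itemize}
\item the inclusion \eqref{eq:cover};
\item the conclusion of Lemma~\ref{lem:sign} for $(p_k,q_k)$;
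\item for $k\ge3$, the absence of invariant curves satisfying
\begin{equation}\label{eq:star}
h^{q_{k-1}}\ge\id+p_{k-1},\qquad h^{q_k}\le\id+p_k.
\end{equation}
\end{itemize}
The third holds at level $k$ by Proposition~\ref{prop:step}, and it persists by the compactness statement of Lemma~\ref{lem:compact} below.

Taking $m$ large enough at each step, we ensure that $V_k\to V$ in $C^\infty(\T)$, that $\Gamma_k\to\Gamma$ uniformly, and that all these statements hold for the limit. The limit is as close as we wish to $(V_1,\Gamma_1)$. The graph $\Gamma$ is invariant under $f_V$, and its circle map $h$ is the uniform limit of the $h_k$.

\emph{Proof of (A).} The rotation number is $\omega=\lim p_k/q_k$, and
\[
0<\omega-\frac{p_k}{q_k}=\sum_{l\ge k}\frac1{q_lq_{l+1}}\le\frac2{q_kq_{k+1}}.
\]
If $\omega$ were rational with denominator $b$, this difference would be at least $1/(bq_k)$. That is impossible for large $k$, so $\omega$ is irrational.

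Suppose that $h^n(\operatorname{int}J_k)+i$ meets $\operatorname{int}J_k$, with $(n,i)\neq(0,0)$. The same is then true for $h_l$ with $l$ large, although $J_k\subset J_l$ is wandering for $h_l$. Hence $J_\infty=\bigcup_k\operatorname{int}J_k$ is wandering for $h$.

\emph{Proof of (B).} By (A), the minimal set of $h$ is a Cantor set disjoint from the orbit of $J_\infty$. By \eqref{eq:cover} it has Hausdorff dimension zero. So does its lift to the Lipschitz graph $\Gamma$.

\emph{Proof of (C).} Consider an invariant curve with rotation number $\rho\in(p_2/q_2,\omega)$. If $p_{k-1}/q_{k-1}<\rho<p_k/q_k$, it satisfies \eqref{eq:star}. If $\rho=p_k/q_k$, then by Lemma~\ref{lem:sign} it satisfies \eqref{eq:star} either for $k$ or for $k+1$. Both cases are excluded. \qed

\section{On invariant curves of a twist map}\label{sec:AM}

General references are \cite{Ba,He,MF}.

\begin{lemma}\label{lem:compact}
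Let $V_n\to V$, and let $\Gamma_n$ be invariant curves of $f_{V_n}$. Suppose that their rotation numbers lie in a compact set, contained in $(0,1)$ in the billiard case. Then a subsequence converges uniformly to an invariant curve of $f_V$, and the circle maps converge too.
\end{lemma}

\begin{proof}
The displacement $h_n(x)-x$ differs from the rotation number by less than $1$. For billiards it also stays away from $0$ and $1$. Indeed, an almost grazing collision is followed by many others, which forces the rotation number to be close to $0$ or $1$. So the curves stay in a compact part of the annulus, where Birkhoff's theorem bounds their Lipschitz constants.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\Gamma$ be a separatrix circle of type $(p,q)$. Every invariant curve of the same map with rotation number $p/q$ contains the periodic orbit of $\Gamma$, and no other periodic point. If it satisfies $h^q\ge\id+p$, it equals $\Gamma$.
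\end{lemma}

\begin{proof}
Write any invariant curve as the graph of $u'$, with circle map $h$. By the twist condition, for fixed $x'$ the function $L_V(x,x')+u(x)-u(x')$ has a strict minimum at $x=h^{-1}(x')$. It is constant on the graph of $h$.

Sum this function along a periodic configuration of type $(p,q)$. If the curve has rotation number $p/q$, we see that its periodic orbits are exactly the minimizers of the periodic action. They are therefore the same for all such curves.

If $h^q\geq\id+p$, the piece of the curve to the right of each periodic point is the right unstable branch of that point. This branch is a link of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
By Lemmas~\ref{lem:compact} and~\ref{lem:unique}, for $V'$ close to $V$ all periodic points of such a curve are close to the hyperbolic orbit. They thus form a single orbit, namely its continuation. The $q$ complementary intervals are permuted cyclically, so $h^q-\id-p$ has the same sign on all of them.
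\end{proof}

\section{Perturbations along an arc}\label{sec:close}

Convergence of arcs means convergence of their intervals, and $C^\infty$ convergence of their functions after an affine reparametrization. We say that a map \emph{carries} an arc to an arc if it maps the first onto the second and induces an increasing diffeomorphism of the intervals. In that case $\psi$ is a smooth increasing coordinate along the arc.

\subsection{Kicks}\label{sec:kick}
Differentiating the equations that define $f_V$ gives
\[
f_{V+\varepsilon V_*}=\bigl(\id+\varepsilon X+O(\varepsilon^2)\bigr)\circ f_V
\]
in $C^\infty$ on compact sets. Here $X$ is, up to sign, the Hamiltonian vector field of $c\,V_*(\psi)$, regarded as a function of the image point.

Suppose that $f_V$ carries an arc to the arc $\{I=0\}$, in coordinates $(t,I)$ for which the area form is a constant multiple of $dt\wedge dI$. Along this arc, the $I$-component of $X$ is a non-zero constant times $\frac d{dt}\bigl(c\,V_*(\psi)\bigr)$. We can therefore prescribe it near a given point, with $V_*$ supported in an arbitrarily short interval. We call this a \emph{kick} at that point.

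\subsection{Correcting one step}
In the rest of this section $V_m\to V$ in $C^\infty(\T)$, and we write $f_m=f_{V_m}$ and $f=f_V$.

\begin{lemma}\label{lem:glue}
Let $B_m\to B$ and $A_m\to A$ be arcs, where $f$ carries $B$ to $A$. Suppose that $A_m$ and $f_m(B_m)$ coincide near both endpoints and have the same integral of $y\,dx$. Let $d_{m,r}$ be the $C^r$ distance between these two graphs, and let $K_m$ be the range of $\psi$ along the step $B_m\to f_m(B_m)$.

For large $m$ there is a smooth function $W_m$, supported in the interior of $K_m$, such that the map generated by $L_{V_m}+c\,W_m(\psi)$ carries $B_m$ to $A_m$. Moreover:
\begin{itemize}
\item $\|W_m\|_{C^r}=O(d_{m,r})$ for every $r$;
\item the new and old maps induced on the interval under $B_m$ differ by $O(d_{m,0})$;
\item they agree at the points that $f_m$ sends into the two end pieces where $A_m$ and $f_m(B_m)$ coincide.
\end{itemize}
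\end{lemma}

\begin{proof}
Prolong $B_m$ slightly, keeping the convergence, and prolong $A_m$ along $f_m(B_m)$. Write $B_m$, $A_m$ and $f_m(B_m)$ as the graphs of $u'$, $v'$ and $\tilde v'$. By the hypothesis on the integrals, we can choose $v=\tilde v$ on both end pieces. Set
\[
\Phi(x,x')=L_{V_m}(x,x')+u(x)-v(x'),
\]
and define $\tilde\Phi$ in the same way with $\tilde v$.

The differential of $\tilde\Phi$ vanishes on the graph $C$ of the interval map induced by $f_m$. We normalize $u$ so that $\tilde\Phi=0$ on $C$. Along $C$ the Hessian of $\tilde\Phi$ is non-zero by the twist condition. Its kernel is therefore the tangent line to $C$, which has positive slope.

Use the coordinates $\psi$ and $\delta=x'-x$. The vector $\partial_\delta=(-\theta,1-\theta)$ is not in that kernel, so $\partial_\delta^2\tilde\Phi\ne0$ on $C$. Regarding $\psi$ as a parameter, consider the equations
\begin{equation}\label{eq:string}
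\Phi+c\,w=0,\qquad \partial_\delta\Phi+w\,\partial_\delta c=0
\end{equation}
for the unknowns $(\delta,w)$. With $\tilde\Phi$ in place of $\Phi$, they are solved by $C$ and $w=0$. The Jacobian determinant there is $-c\,\partial_\delta^2\tilde\Phi$, which is bounded away from zero uniformly in $m$.

The implicit function theorem gives a solution $(\delta_m(\psi),W_m(\psi))$ of \eqref{eq:string}. It differs from the previous solution by $O(d_{m,r})$ in $C^r$, and equals it on the end pieces.

The function $\Phi+c\,W_m(\psi)$ vanishes along the curve $\delta=\delta_m(\psi)$, and so does its $\delta$-derivative. Its whole differential therefore vanishes on this curve. This says precisely that the new map sends the point of $B_m$ over $x$ to the point of $A_m$ over $x'$.
\end{proof}

\subsection{Closing up a link}
Let $(p,q)$ and $(p_*,q_*)$ be pairs of integers, possibly depending on $m$, with $q\ge1$ and $pq_*-p_*q=1$. Put $R_m=f_m^{[p,q]}$ and $S_m=f_m^{[p_*,q_*]}$.

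\begin{lemma}\label{lem:close}
Let $P_m$ be a hyperbolic fixed point of $R_m$ with positive eigenvalues. Let $A_m$ be an arc with left endpoint $P_m$ and right endpoint $S_m(P_m)$. Assume that:
\begin{enumerate}
\item $A_m$ coincides with an unstable branch of $R_m$ near its left endpoint, and with a stable branch near its right endpoint;
\item $f_m^j$ carries $A_m$ to an arc for $1\le j\le q$;
\item $A_m$ and $R_m(A_m)$ converge to the same arc $A$, and $f$ carries some arc to $A$.
\end{enumerate}
Let $d_{m,r}$ be the $C^r$ distance between $A_m$ and $R_m(A_m)$. Then, for large $m$, there is $W_m\in C^\infty(\T)$ with $\|W_m\|_{C^r}=O(d_{m,r})$ such that
\[
\Gamma_m=\bigcup_{i\in\Z}\ \bigcup_{0\le j<q}T^if_m^j(A_m)
\]
is an invariant curve of $f_{V_m+W_m}$.

The map is unchanged near the orbit of $P_m$. The new return map of $A_m$ differs from $R_m$ by $O(d_{m,0})$. It agrees with $R_m$ at the points that $R_m$ sends into the end pieces where $R_m(A_m)$ and $A_m$ coincide.
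\end{lemma}

\begin{proof}
Label the arc $T^if_m^j(A_m)$ by the class of $(i,j)$ in $\Z^2/\Z(-p,q)$. Its right endpoint is the left endpoint of the arc whose label is larger by $(-p_*,q_*)$. This element generates the quotient group, and $q$ times it is the class of $(1,0)$. By (2), the arcs therefore follow one another from left to right and form the graph of a continuous $1$-periodic function.

The map $f_m$ sends each of these arcs to another one, except for the translates of $B_m=f_m^{-1}R_m(A_m)$. The arc $B_m$ is sent to $R_m(A_m)$ instead of $A_m$.

By (1), these two arcs coincide near their endpoints. The difference of their integrals of $y\,dx$ is the difference of the actions of the periodic orbits of $S_m(P_m)$ and $P_m$. These are the same orbit up to translation, so the difference is zero. Lemma~\ref{lem:glue} applies.

Finally, $f_m$ induces an increasing homeomorphism of the $x$-coordinate along $\Gamma_m$, so $\psi$ increases along $\Gamma_m$ with degree one. We may thus extend $W_m$ periodically, and this changes the dynamics on no arcs other than the translates of $B_m$.
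\end{proof}

If the new return map moves every interior point of $A_m$ to the right, then $\Gamma_m$ is a separatrix circle of type $(p,q)$.

\section{The first separatrix circle. Proof of Proposition~\ref{prop:first}}\label{sec:first}

Let $\Gamma_0=\{y=H(x)\}$ have rotation number $p/q$ in lowest terms, and put $I=y-H(x)$. In the coordinates $(x,I)$, the matrix $Df_0$ along $\Gamma_0$ is upper triangular. Its diagonal entries are positive, and so is its off-diagonal entry, by the twist condition. Since $f_0^{[p,q]}$ preserves area and fixes $\Gamma_0$ pointwise,
\[
f_0^{[p,q]}(x,I)=\bigl(x+\alpha(x)I+O(I^2),\ I+\gamma(x)I^2+O(I^3)\bigr),\qquad\alpha>0 .
\]

Fix $x_0$, and make a kick $\varepsilon^2V_*$ at the point of $\Gamma_0$ over $x_0$. Write $f_\varepsilon=f_{\varepsilon^2V_*}$ and $R_\varepsilon=f_\varepsilon^{[p,q]}$. In the variables $(x,Y)$, where $I=\varepsilon Y$, we have
\begin{equation}\label{eq:euler}
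R_\varepsilon=\id+\varepsilon X+O(\varepsilon^2),\qquad X=\bigl(\alpha(x)Y,\ k(x)+\gamma(x)Y^2\bigr),
\end{equation}
in $C^\infty$ on compact sets. We choose the kick so that $k(x)=x-x_0$ near $x_0$.

The vector field $X$ has a saddle at $(x_0,0)$. Its right unstable branch and its left stable branch are locally graphs lying in $Y>0$. The implicit function theorem, applied to $(R_\varepsilon-\id)/\varepsilon$, gives a hyperbolic fixed point $P_\varepsilon\to(x_0,0)$.

By the convergence of Euler's method, $R_\varepsilon^{\lfloor1/\varepsilon\rfloor}$ tends in $C^\infty$, near $(x_0,0)$, to the time-one map of $X$. Local invariant manifolds depend continuously on the map in every $C^r$ topology \cite{HPS}. Those of $P_\varepsilon$ therefore converge in $C^\infty$ to those of $X$.

Choose $(p_*,q_*)$ with $pq_*-p_*q=1$. On $\Gamma_0$, the map $f_0^{[p_*,q_*]}$ sends each point $x$ to the next point $\sigma(x)>x$ of its orbit. In the rescaled variables, $S_\varepsilon=f_\varepsilon^{[p_*,q_*]}$ converges to $(x,Y)\mapsto(\sigma(x),Y/\sigma'(x))$. So the left stable branch of $S_\varepsilon(P_\varepsilon)$ also converges to a graph in $Y>0$.

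Using cut-off functions, join $P_\varepsilon$ to $S_\varepsilon(P_\varepsilon)$ by an arc $A_\varepsilon=\{I=\varepsilon Z_\varepsilon(x)\}$ with the following properties:
\begin{itemize}
\item it follows the two branches on end pieces of fixed length;
\item $Z_\varepsilon$ converges in $C^\infty$ to a function $Z$ that is positive on $(x_0,\sigma(x_0))$.
\end{itemize}
The first $q$ iterates of $A_\varepsilon$ converge to pieces of $\Gamma_0$. By \eqref{eq:euler}, the arcs $R_\varepsilon(A_\varepsilon)$ and $A_\varepsilon$ are $O(\varepsilon^2)$ apart in every $C^r$ norm. Lemma~\ref{lem:close} makes the union of the iterates invariant, at the cost of a perturbation of size $O(\varepsilon^2)$.

On end pieces of fixed length the return map is unchanged, so it moves interior points to the right. On the rest of the arc it moves $x$ by $\varepsilon\alpha Z+o(\varepsilon)>0$. We have obtained a separatrix circle. \qed

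\section{Prescribing the return map. Proof of Proposition~\ref{prop:step}(i)}\label{sec:step}

Write $f=f_V$ and $F=f^{[p,q]}$. Let $\Lambda$ be the link over $J$, let $z$ be its right endpoint, and let $\Lambda^+$ be the next link. Choose $(p_0,q_0)$ with $q_0\ge1$ and $p_0q-pq_0=1$. Then $G=f^{[p_0,q_0]}$ maps $\Lambda^+$ to $\Lambda$. Set
\[
(p_m,q_m)=(p_0+mp,\ q_0+mq).
\]
Thus $f^{[p_m,q_m]}=GF^m$ and $p_mq-pq_m=1$.

\subsection{The separatrix map}
We use the area-preserving version of Sternberg's theorem \cite{St,BLW}. It gives $C^\infty$ coordinates $(a,b)$ near $z$, in which the area form is $\pm da\wedge db$ and
\[
F(a,b)=\bigl(aM(ab),\ b/M(ab)\bigr),\qquad M(0)=\mu .
\]
We choose the signs so that $\Lambda=\{a=0,\ b\ge0\}$ and $\Lambda^+=\{b=0,\ a\ge0\}$ near $z$. Put
\[
I=ab,\qquad t=-\log_\mu b,\qquad \tau=\log_\mu a,\qquad \nu(I)=\log_\mu M(I).
\]
The map $F$ preserves $I$ and adds $\nu(I)=1+O(I)$ to both $t$ and $\tau$. By this rule we extend $(t,I)$ to coordinates along the interior of $\Lambda$, and $(\tau,I)$ along the interior of $\Lambda^+$. The area form is the same constant multiple of $dt\wedge dI$ and of $d\tau\wedge dI$.

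An orbit starting at $(t,I)$ with $I>0$ small passes the saddle. After $n$ iterations of $F$ it has
\begin{equation}\label{eq:passage}
\tau=t+\log_\mu I+n\,\nu(I).
\end{equation}
Since $G$ preserves area and commutes with $F$,
\begin{equation}\label{eq:G}
G(\tau,I)=\bigl(\beta(\tau)+O(I),\ I/\beta'(\tau)+O(I^2)\bigr),
\end{equation}
where $\beta$ is an increasing diffeomorphism of $\R$ with $\beta(\tau+1)=\beta(\tau)+1$.

In the coordinate $t$, the interval $J$ has length less than $1$. Choose $t_0<t_1<t_2<t_0+1$ with $J\subset[t_1,t_2]$. In Section~\ref{sec:zone} we shall require $[t_1,t_2]$ to fill most of $[t_0,t_0+1]$.

\subsection{A new saddle}
Make a kick $\mu^{-m}V_*$ at the point $t=t_0-1$ of $\Lambda$, with short support. Let $f_m$ be the perturbed map, and put $R_m=f_m^{[p_m,q_m]}$ and $F_m=f_m^{[p,q]}$. Rescale by $I=\mu^{-m}Y$.

Consider returns by $R_m$ that start and end in $|t-t_0-\frac12|\le1$, with $Y$ initially in a compact subset of $(0,\infty)$. Such an orbit can meet the kick only during its last $3q$ steps, so $R_m=F_m^3\,GF^{m-3}$ there. We have $m(\nu(I)-1)=O(m\mu^{-m})$ in every $C^r$ norm in the variable $Y$. Hence \eqref{eq:passage}, \eqref{eq:G} and Section~\ref{sec:kick} show that $R_m$ converges in $C^\infty$ to the area-preserving map
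\begin{equation}\label{eq:limit}
R_\infty(t,Y)=\Bigl(t',\ \frac Y{\beta'(\tau)}+s(t')\Bigr),\qquad \tau=t+\log_\mu Y,\quad t'=\beta(\tau).
\end{equation}
Here $s$ is $1$-periodic, and we may prescribe $s(t_0)$ and $s'(t_0)$. In the same region $F_m=F$, and this map converges to $(t,Y)\mapsto(t+1,Y)$.

For each $t$, the map $Y\mapsto t'$ is an increasing diffeomorphism from $(0,\infty)$ onto $\R$. Let $Y_0$ be the height at which $t_0$ returns to $t_0$. Choose $s(t_0)$ so that $(t_0,Y_0)$ is a fixed point of $R_\infty$.

The trace of $DR_\infty$ at this point is affine in $s'(t_0)$, with slope $\partial t'/\partial Y>0$. Choose $s'(t_0)$ so that the trace exceeds $3$. The fixed point is then hyperbolic, with multiplier greater than $2$. Its local invariant manifolds are graphs over $t$, because $\partial t'/\partial Y\ne0$.

For large $m$, the map $R_m$ has a nearby hyperbolic fixed point $P_m$, with multiplier greater than $2$. It also fixes $F_m(P_m)$, which tends to $(t_0+1,Y_0)$. The local invariant manifolds of these two points converge in $C^\infty$ to those of their limits.

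\subsection{Choice of the new link}
On the right unstable branch of $(t_0,Y_0)$ and on the left stable branch of $(t_0+1,Y_0)$, the map $R_\infty$ increases $t$. Choose an increasing diffeomorphism $g$ of $[t_0,t_0+1]$ which agrees with these two local dynamics near the endpoints and satisfies
\begin{equation}\label{eq:g}
g(t)>t\quad\text{for }t_0<t<t_0+1,\qquad g(t_1)>t_2.
\end{equation}
This is possible because the agreement is needed only on arbitrarily small neighborhoods of the endpoints. Define
\[
Z(t)=\mu^{\beta^{-1}(g(t))-t}.
\]
This is the unique positive function such that $R_\infty$ sends $(t,Z(t))$ to a point with $t'=g(t)$. In particular, its graph follows the two branches near the endpoints.

Using cut-off functions, choose $Z_m\to Z$ in $C^\infty$ so that the arc
\[
A_m=\{I=\mu^{-m}Z_m(t)\}
\]
joins $P_m$ to $F_m(P_m)$ and follows their branches on end pieces of fixed length.

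\subsection{The iterates are arcs}
We check the hypotheses of Lemma~\ref{lem:close}, with $S_m=F_m$. Hypothesis (1) holds by construction.

By \eqref{eq:limit}, $R_m(A_m)$ is a graph $I=\mu^{-m}\tilde Z_m(t)$ with $\tilde Z_m$ bounded in $C^\infty$. So $A_m$ and $R_m(A_m)$ converge to the same piece of $\Lambda$. This gives (3), with
\begin{equation}\label{eq:size}
d_{m,r}=O(\mu^{-m})\qquad\text{for every }r.
\end{equation}

It remains to check (2). All links are arcs, and their tangents at the saddles are not vertical. So in a small neighborhood $U$ of $z$ we have
\[
\partial_a(x\circ f^i)>0,\qquad\partial_b(x\circ f^i)<0,\qquad 0\le i<q.
\]
Parametrize $F^n(A_m)$, $n\le m$, by the initial value of $t$. Uniformly in $n$, its coordinate $t$ has derivative $1+o(1)$. By \eqref{eq:passage}, its coordinate $\tau$ has derivative
\[
1+(\log_\mu Z)'+o(1)=(\beta^{-1}\circ g)'+o(1)>0.
\]
Thus $b$ decreases and $a$ increases along $F^n(A_m)$. Whenever $F^n(A_m)\subset U$, it follows that $x$ has positive derivative along each $f^iF^n(A_m)$, $0\le i<q$.

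This covers all iterates except a bounded number at the beginning and at the end of the return. Those converge in $C^\infty$, with their orientation, to pieces of links of $\Gamma$. Hence (2) holds. Since $U$ can be taken arbitrarily small, the same description shows that the union $\Gamma_m$ of the iterates converges uniformly to $\Gamma$.

\subsection{Conclusion}
Lemma~\ref{lem:close} makes $\Gamma_m$ invariant under $f_{\hat V_m}$, where
\[
\hat V_m=V+\mu^{-m}V_*+W_m.
\]
By \eqref{eq:size}, $\hat V_m-V=O(\mu^{-m})$ in every $C^r$ norm.

In the coordinate $t$, the new return map of $A_m$ converges uniformly to $g$. On end pieces of fixed length it is the dynamics of the two branches. By \eqref{eq:g}, for large $m$ it moves every interior point to the right, and it moves $J$ off itself. Therefore $\Gamma_m$ is a separatrix circle of type $(p_m,q_m)$ for which $J$ is wandering. Its multiplier is that of $P_m$. \qed

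\section{The region of instability. Proof of Proposition~\ref{prop:step}(ii)}\label{sec:zone}

We keep the notation of Section~\ref{sec:step} and assume $\mu>2$. Define
\[
Y_+(t,t')=\mu^{\beta^{-1}(t')-t},\qquad Y_-(t,t')=\frac{Y_+(t,t')}{\beta'(\beta^{-1}(t'))}.
\]
In the limit, an unperturbed return from $t$ to $t'$ starts at height $Y_+$ and ends at height $Y_-$. Both functions are invariant under $(t,t')\mapsto(t+1,t'+1)$, and both are multiplied by $\mu$ when $t'$ increases by $1$. Put
\[
D(t)=Y_+(t,g(t))-Y_-(g^{-1}(t),t),\qquad \kappa=Y_+(t_0,t_0)+Y_-(t_0,t_0).
\]

By \eqref{eq:g}, $g$ maps $[t_1,t_2]$ into $(t_2,t_0+1)$, and $g^{-1}$ maps it into $(t_0,t_1)$. Let $t_1\to t_0$ and $t_2\to t_0+1$. Then, uniformly in the choice of $g$,
\[
D(t_1)-D(t_2)\to(\mu-1)\kappa,\qquad Y_+(t_1,t_1)+Y_-(t_2,t_2)\to\kappa .
\]
Since $\mu>2$, we can fix $t_1$ and $t_2$, before choosing $g$, so that
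\begin{equation}\label{eq:jump}
D(t_1)-D(t_2)>Y_+(t_1,t_1)+Y_-(t_2,t_2).
\end{equation}

Suppose that, for infinitely many $m$, the map $f_{\hat V_m}$ has an invariant curve $\Gamma_m^*$ satisfying \eqref{eq:between}. Its rotation number lies in $[p/q,\,p_m/q_m]$. By Lemmas~\ref{lem:compact} and~\ref{lem:unique}, $\Gamma_m^*\to\Gamma$ uniformly. We shall deduce that
\begin{equation}\label{eq:bounds}
-Y_-(t,t)\le D(t)\le Y_+(t,t)\qquad\text{for }t\in\{t_1,t_2\},
\end{equation}
which contradicts \eqref{eq:jump}.

Write $\hat F$ and $\hat G$ for the perturbed versions of $F$ and $G$. Fix $t\in\{t_1,t_2\}$. Let $\zeta$ be a point of $\Gamma_m^*$ near $\Lambda$ with this coordinate, and put $\zeta^-=\hat F^{-3}(\zeta)$. The forward orbit of $\zeta$ and the backward orbit of $\zeta^-$ are unperturbed until they have passed a saddle.

\emph{Step 1: the change of height.} Consider the function $I-I\circ\hat F^{-3}$ near the point of $\Lambda$ with coordinate $t$. It vanishes for the unperturbed map, so it is $O(\mu^{-m})$ in $C^1$. At the point of $\Gamma_m$ with coordinate $t$, it equals $\mu^{-m}(D(t)+o(1))$ by construction. That point is at distance $o(1)$ from $\zeta$. Hence
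\begin{equation}\label{eq:diff}
\mu^mI(\zeta)-\mu^mI(\zeta^-)=D(t)+o(1).
\end{equation}

\emph{Step 2: lower bounds.} If $I(\zeta)<0$, the forward orbit of $\zeta$ leaves the saddle along the branch $a<0$. It then reaches a definite distance from $\Gamma$, which is impossible because $\Gamma_m^*\to\Gamma$. If $I(\zeta^-)<0$, the backward orbit of $G^{-1}(\zeta^-)$ leaves along the branch $b<0$, which is impossible for the same reason. So both heights are non-negative for large $m$.

\emph{Step 3: upper bounds.} Suppose that $\mu^mI(\zeta)\ge Y_+(t,t)+\eta$ along a subsequence, for some fixed $\eta>0$. Choose $n\le m$ such that
\[
Y_+(t,t)+\eta\le\mu^nI(\zeta)<\mu\,\bigl(Y_+(t,t)+\eta\bigr).
\]
Then $n\to\infty$, since $I(\zeta)\to0$. The perturbation changes the position of the return by only $o(1)$. So, by \eqref{eq:passage} and \eqref{eq:G}, the map $\hat G\hat F^n$ moves $\zeta$ a definite distance to the right.

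By the first inequality in \eqref{eq:between}, $\hat F$ moves no point of $\Gamma_m^*$ to the left. Hence $\hat G\hat F^m=\hat F^{m-n}\hat G\hat F^n$ also moves $\zeta$ strictly to the right. This contradicts the second inequality in \eqref{eq:between}.

Similarly, suppose that $\mu^mI(\zeta^-)\ge Y_-(t,t)+\eta$, and choose $n\le m$ in the same way. The function $Y_-$ decreases in its first argument, so $(\hat G\hat F^n)^{-1}(\zeta)$ lies a definite distance to the left of $\zeta$. This gives the same contradiction.

We have shown that
\[
0\le\mu^mI(\zeta)\le Y_+(t,t)+o(1),\qquad 0\le\mu^mI(\zeta^-)\le Y_-(t,t)+o(1).
\]
Together with \eqref{eq:diff}, this proves \eqref{eq:bounds} and completes the proof. \qed

\begin{thebibliography}{BFLS}

\bibitem[Ar1]{Ar1} M.-C. Arnaud, \emph{A nondifferentiable essential irrational invariant curve for a $C^1$ symplectic twist map}, J. Mod. Dyn. 5 (2011).

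\bibitem[Ar2]{Ar2} M.-C. Arnaud, \emph{Boundaries of instability zones for symplectic twist maps}, J. Inst. Math. Jussieu 13 (2014).

\bibitem[AF]{AF} A. Avila and B. Fayad, \emph{Non-differentiable irrational curves for $C^1$ twist map}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[BFLS]{BFLS} I. Baldom\'a, A. Florio, M. Leguil and T. M.-Seara, \emph{Chaoticity of generic analytic convex billiards}, arXiv:2605.19897 (2026).

\bibitem[Ba]{Ba} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported 1 (1988).

\bibitem[BLW]{BLW} A. Banyaga, R. de la Llave and C. E. Wayne, \emph{Cohomology equations near hyperbolic points and geometric versions of Sternberg linearization theorem}, J. Geom. Anal. 6 (1996).

\bibitem[BM]{BM} M. Bialy and A. E. Mironov, \emph{The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables}, Ann. of Math. 196 (2022).

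\bibitem[GT]{GT} V. Gelfreich and D. Turaev, \emph{Universal dynamics in a neighborhood of a generic elliptic periodic point}, Regul. Chaotic Dyn. 15 (2010).

\bibitem[Ha]{Ha} G. R. Hall, \emph{A $C^\infty$ Denjoy counterexample}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[He]{He} M. R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol.~1}, Ast\'erisque 103--104 (1983).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[KZ]{KZ} V. Kaloshin and K. Zhang, \emph{Density of convex billiards with rational caustics}, Nonlinearity 31 (2018); arXiv:1706.07968.

\bibitem[La]{La} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973).

\bibitem[MF]{MF} J. N. Mather and G. Forni, \emph{Action minimizing orbits in Hamiltonian systems}, in Lecture Notes in Math. 1589, Springer, 1994.

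\bibitem[OA]{OA} OpenAI, \emph{Continuous phase foliations create analytic caustic collars}, and \emph{Rigidity of smooth billiards with a continuous caustic collar}, preprints, github.com/openai/math (2026).

\bibitem[PT]{PT} G. N. Piftankin and D. V. Treshchev, \emph{Separatrix maps in Hamiltonian systems}, Russian Math. Surveys 62 (2007).

\bibitem[St]{St} S. Sternberg, \emph{The structure of local homeomorphisms, III}, Amer. J. Math. 81 (1959).

\end{thebibliography}

\end{document}
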